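# Formal groups classify Calabi–Yau deformations of zigzag algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach an $A_\infty$-deformation $Z_F$ of a zigzag algebra to every one-dimensional formal group law $F$. For a wild quiver and a torsion-free base ring, this gives a bijection between formal group laws and 2-Calabi–Yau deformations, up to strict isomorphism. On a K3 or abelian surface over any field, the derived endomorphism algebra of a collection of simple objects is $Z_F$, where $F$ is the formal Brauer group. Hence the Kaledin–Lehn formality statement holds in characteristic $p$ exactly for supersingular surfaces. In Dynkin type we classify all $A_\infty$-deformations: they correspond bijectively to Artin's rational double points.

## 1. Introduction

Let $Q$ be a finite connected quiver with at least one arrow; loops and multiple arrows are allowed. Call $Q$ *wild* if it is neither Dynkin nor extended Dynkin, where a single loop counts as extended Dynkin. Let $Z(Q)$ be the Koszul dual of the 2-dimensional Ginzburg dg algebra of $Q$. For a tree it is the zigzag algebra. For one vertex with $g$ loops it is the cohomology ring of a genus $g$ surface. These algebras are the Ext algebras of collections of simple objects in 2-Calabi–Yau categories, so their $A_\infty$-structures describe such categories locally.

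### Known results

- For a tree, $Z(Q)$ is intrinsically formal exactly when $Q$ is Dynkin and the characteristic is good. This is due to Seidel–Thomas, Etgü–Lekili, Lekili–Ueda and Liu–Wang [ST, EL, LU, LW]. Liu and Wang identify the first-order deformations in terms of $\mathrm{HH}_0$ of the preprojective algebra, which Schedler computed over $\mathbb Z$ [S].
- Over fields of characteristic zero, Calabi–Yau deformations are trivial [VdB, D]. The Kaledin–Lehn conjecture, that $\mathrm{RHom}(E,E)$ is formal for a polystable sheaf on a complex K3 surface, was proved in [BZ] and extended in [BMM].
- In characteristic $p$, particular nontrivial deformations are known. Multiplicative and additive preprojective algebras of Dynkin type differ in bad characteristic [EL, K]. The mod $p$ cochains of a surface of genus at least two are not formal, the first obstruction being $m_{2p}$ [Pro]. Takashima [T] determines when the singularity category of a rational double point is standard.

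### New results

An $A_\infty$-deformation of $Z(Q)$ is the same as a noncommutative series $r=\sum_a[a,a^*]+\text{higher terms}$ (Lemma 2.1). Let $F$ be a one-dimensional commutative formal group law. We call $r$ an **$F$-relation** if, in every nilpotent matrix representation, the eigenvalues of $r$ add up to zero in the group $F$. An isomorphism of deformations or of formal group laws is *strict* if its linear term is the identity.

**Theorem A.** *Let $R$ be a commutative ring.*

1. *For every formal group law $F$ over $R$ there is an $F$-relation. The corresponding deformation $Z_F$ is unique up to strict isomorphism.*
2. *Let $Q$ be wild. Then $Z_F$ and $Z_G$ are strictly isomorphic if and only if $F$ and $G$ are. Over a field, the same holds without the word "strictly".*
3. *Let $Q$ be wild and let $R$ be torsion-free as an abelian group. For a deformation of $Z(Q)$ over $R$, the following are equivalent: (a) it is Calabi–Yau; (b) it becomes trivial over $R\otimes\mathbb Q$; (c) it is strictly isomorphic to some $Z_F$.*

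The Calabi–Yau condition is the weak one, recalled in §5. The additive group gives the trivial deformation. The multiplicative group gives the completed multiplicative preprojective algebras and the completed group algebras of surface groups. Other formal groups arise in algebraic geometry.

**Theorem B.** *Let $X$ be a K3 or abelian surface over a field $k$, and let $F$ be a formal group law for its formal Brauer group. Let $E_1,\dots,E_m\in D^b(X)$ satisfy*
$$\mathrm{Ext}^{<0}(E_i,E_j)=0,\qquad \dim_k\mathrm{Hom}(E_i,E_j)=\delta_{ij}.$$
*Assume that their $\mathrm{Ext}^1$-quiver is connected and has an arrow. Then it is the double of a quiver $Q$, and for $E=\bigoplus E_i$ we have*
$$\mathrm{RHom}(E,E)\simeq Z_F.$$
*In particular, $\mathrm{RHom}(E,E)$ is formal if $\operatorname{char}k=0$ or $X$ is supersingular (that is, $F$ has infinite height). If $Q$ is wild, then $\mathrm{RHom}(E,E)$ determines the formal Brauer group. If moreover $F$ has finite height $h$ in characteristic $p$, then $\mathrm{RHom}(E,E)$ is not formal, and the first higher product that cannot be removed is $m_{2p^h}$.*

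The theorem applies to the simple summands of a polystable object. The wild case occurs on every K3 surface over an algebraically closed field: take the ideal sheaf of two points.

For the Dynkin case, define $\Delta(\Gamma,p)$ by the following table. It is empty in all other cases.

| | $D_n$ | $E_6$ | $E_7$ | $E_8$ |
|---|---|---|---|---|
| $p=2$ | $4,8,\dots,4(\lfloor n/2\rfloor-1)$ | $4$ | $4,8,16$ | $4,8,16,28$ |
| $p=3$ | | $6$ | $6$ | $6,18$ |
| $p=5$ | | | | $10$ |

**Theorem C.** *Let $k$ be algebraically closed of characteristic $p\ge0$, and let $Q$ have Dynkin graph $\Gamma$ of type $D$ or $E$. Up to isomorphism, $Z(Q)$ has exactly $1+|\Delta(\Gamma,p)|$ deformations. They are the trivial one and, for each $d\in\Delta(\Gamma,p)$, a unique one whose first irremovable higher product is $m_d$.*

*They correspond bijectively to the complete rational double points of type $\Gamma$ over $k$. The deformation given by $r$ corresponds to the singularity whose stable Auslander algebra is the completed path algebra of the double quiver modulo $r$.*

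In type $A$ all deformations are trivial. The injectivity statement in Theorem C overlaps with [T]. The main point is that every deformation comes from a rational double point.

The main external inputs are Schedler's theorems, Lazard's theory of formal group laws, and Artin's classification. The key observation is that Lazard's cocycles match the torsion classes of Hesselholt and Rains studied in [S] (Lemma 3.4). Those classes were originally motivated by noncommutative Witt vectors.

## 2. Deformations as relations

Put $S=R^{Q_0}$. Let $P$ be the completed path algebra of the double of $Q$, and $J$ its arrow ideal. For an $S$-bimodule $M$, put $M^\natural=\bigoplus_i e_iMe_i$. Let
$$\mathrm{tr}:P\to P_{\rm cyc}=P/\overline{[P,P]}$$
be the projection. The target has a topological basis of *necklaces*, that is, closed paths up to rotation. A subscript $d$ on a graded module denotes its part of path degree $d$.

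Put $\mu=\sum_{a\in Q_1}[a,a^*]$. Let $\Pi$ be the graded preprojective algebra, with relation $\mu$, and put $\Lambda=\Pi/[\Pi,\Pi]$. Note that $\Lambda(R)=\Lambda(\mathbb Z)\otimes R$.

A *relation* is an element $r\in P^\natural$ with $r\equiv\mu\pmod{J^3}$. Let $P'$ be obtained from $P$ by adjoining a loop $s_i$ of path degree 2 at each vertex. Put $s=\sum s_i$, and let $\mathfrak s$ be the closed ideal generated by $s$. For $\sigma\in P'$, write $\sigma(r)\in P$ for the result of substituting $r$ for $s$. Put
$$(r)=\{\sigma(r):\sigma\in\mathfrak s\},\qquad A_r=P/(r).$$
Over a field, $(r)$ is closed by linear compactness.

Comparing quadratic terms shows that any relation in $(r)$ has the form $\sigma(r)$ with $\sigma=s+\text{higher terms}$. Since $s\mapsto\sigma$ is an automorphism of $P'$ preserving $\mathfrak s$, such a relation also generates $(r)$.

The algebra $Z(Q)$ has basis $e_i$ in degree 0, $a^\vee$ in degree 1 for the arrows $a$ of the double, and $\omega_i$ in degree 2. A *deformation* is a minimal $A_\infty$-structure extending its product and strictly unital over $S$. Equivalently, we regard it as an $A_\infty$-category with object set $Q_0$. Non-strict isomorphisms may permute the objects.

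Using the bar sign convention, a relation $r$ defines a deformation $Z_r$ by
$$m_n(a_1^\vee,\dots,a_n^\vee)=\sum_i(\text{coefficient of }a_1\cdots a_n\text{ in }e_ir)\,\omega_i .$$
In particular $Z(Q)=Z_\mu$. A *strict automorphism* of $P$ is a continuous $S$-algebra automorphism inducing the identity on $J/J^2$.

**Lemma 2.1.** *Every deformation is some $Z_r$. Two deformations $Z_r,Z_{r'}$ are strictly isomorphic if and only if a strict automorphism of $P$ carries $(r)$ to $(r')$. Over a field, they are isomorphic if and only if $A_r\cong A_{r'}$.*

*Proof.* For degree reasons, all structures and morphisms are augmented. The dual bar construction is the completed dg algebra $B_r=P\langle\langle t_i\rangle\rangle$. Here the $t_i$ are loops of cohomological degree $-1$ and path degree 2, and the differential is $\delta t=r$ for $t=\sum t_i$. Every relation $r$ is allowed, since $\delta^2=0$ automatically.

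An $A_\infty$-morphism is dual to a continuous dg map. Such a map consists of a map $\varphi$ on $P$ together with $t\mapsto\sum x_jty_j$, where $\varphi(r)=\sum x_jr'y_j$. This proves the strict statement.

Over a field, an isomorphism $A_r\to A_{r'}$ preserves the radical. After conjugation it permutes the $e_i$. It then lifts to an automorphism of $P$, and hence to a dg isomorphism. The converse follows by taking $H^0$. ∎

**Lemma 2.2.** *Let $r$ be a relation and $z\in P_d^\natural$, with $d\ge3$. If $\mathrm{tr}\,z=0$, a strict automorphism carries $r$ to $r+z$ modulo $J^{d+1}$. If $z$ merely vanishes in $\Lambda_d$, the same can be achieved by a strict automorphism and a change of generator of the ideal. These transformations tend to the identity as $d\to\infty$.*

*Proof.* If $\mathrm{tr}\,z=0$, write $z=\sum_{a\in Q_1}([a,z_a]+[z'_a,a^*])$ and substitute $a\mapsto a+z'_a$, $a^*\mapsto a^*+z_a$. In general $z=z'+\sum x_j\mu y_j$ with $\mathrm{tr}\,z'=0$, and we also replace $r$ by $r+\sum x_jry_j$. ∎

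The use of $\mathrm{HH}_0$ in the next lemma follows Kaplan [K].

**Lemma 2.3.** *Over a field, let $r\equiv\mu+z\pmod{J^{d+1}}$, where $z\in P_d^\natural$ is nonzero in $\Lambda_d$ and $d\ge3$. Then $d$ is the least $n$ such that*
$$\dim\mathrm{HH}_0(A_r/J^{n+1})\ne\dim\mathrm{HH}_0(A_\mu/J^{n+1}).$$
*Thus $d$ is an isomorphism invariant, and $m_d$ is the first irremovable higher product.*

*Proof.* For $n<d$ the two truncated algebras coincide. For $n=d$, let $W$ be $P_{\rm cyc}$ modulo $\mathrm{tr}(J\mu)$ and all terms of degree $>d$. The two spaces are the quotients of $W$ by the elements $\mathrm{tr}(e_ir)$ and $\mathrm{tr}(e_i\mu)$, respectively. As $Q$ is connected, the only linear relation among the $\mathrm{tr}(e_i\mu)$ is that their sum vanishes. The $\mathrm{tr}(e_ir)$ are therefore independent, because their sum is $\mathrm{tr}\,z\neq0$ in $W_d=\Lambda_d$. ∎

### Quoted results

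For $n\ge2$, let $\nu(n)=p$ if $n$ is a power of a prime $p$, and $\nu(n)=1$ otherwise. Put
$$C_n=\frac{(T_1+T_2)^n-T_1^n-T_2^n}{\nu(n)},\qquad \rho_n=\frac{\mathrm{tr}(\mu^n)}{\nu(n)} .$$
Both have integer coefficients.

**(L)** (Lazard [La].) The universal formal group law is defined over a polynomial ring over $\mathbb Z$. Two laws that agree in degrees $<n$ differ in degree $n$ by $cC_n$ for some $c\in R$. Given one of the two laws, every $c\in R$ occurs. Over a field of characteristic $p$, a law of infinite height is isomorphic to the additive law. A law of height $h<\infty$ is isomorphic to $T_1+T_2+cC_{p^h}+\cdots$ with $c\neq0$.

**(P1)** ([An, EE, EG].) If $Q$ is not Dynkin, then $B_\mu$ has cohomology only in degree 0 over every field. Hence $\Pi(\mathbb Z)$ is a free abelian group, and the same vanishing holds over every $R$. For $I=(\mu)$ in the graded path algebra, the map $x_0\otimes\dots\otimes x_m\mapsto x_0\mu x_1\cdots\mu x_m$ identifies $\Pi^{\otimes_S(m+1)}$ with $I^m/I^{m+1}$. No nonzero element of $\Pi$ is killed by left multiplication by all arrows. Over a field, $\Pi$ has global dimension 2.

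**(P2)** ([CBEG, §8.2].) If $Q$ is wild, the centre of $\Pi(\mathbb Q)$ is $\mathbb Q$.

**(P3)** (Schedler [S, §1.1].) If $Q$ is wild, the torsion subgroup of $\Lambda_{2n}(\mathbb Z)$ for $n\geq2$ is cyclic of order $\nu(n)$, generated by $\rho_n$. There is no other torsion.

**Lemma 2.4.** *Let $Q$ be non-Dynkin and $r$ a relation. Every element of $(r)\cap J^d$ is a convergent sum $\sum x_jry_j$ with $\deg x_j+\deg y_j\ge d-2$. Hence $(r)$ is closed and $\mathrm{gr}\,A_r=\Pi$.*

*Proof.* Write the element as $\delta b$ with $b\in B_r^{-1}$. If the lowest part of $b$ has path degree $<d$, it is a cycle of $B_\mu$. By (P1), it is the boundary in $B_\mu$ of some homogeneous $b'$. Replace $b$ by $b-\delta b'$, computed in $B_r$, and repeat. ∎

## 3. The $F$-trace

Until Lemma 3.3, $P$ may be the completed path algebra of any finite quiver whose arrows have positive degrees. In particular, it may be $P'$.

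Let $N$ be a commutative nilpotent non-unital $R$-algebra. The series $T_1+_F\dots+_FT_n$ is a power series in the elementary symmetric functions. For an $n\times n$ matrix $M$ over $N$, we can therefore evaluate it at the eigenvalues of $M$, using only the characteristic polynomial. Call the result $\mathrm{Tr}_F M\in F(N)$. Identities involving it may be checked after adjoining the eigenvalues, since $N$ embeds in a nilpotent ideal of the splitting algebra.

An *$N$-representation* assigns a size to each vertex and a matrix over $N$ to each arrow. Each $x\in J^\natural$ then acts by a block diagonal matrix, so $\mathrm{Tr}_Fx$ is a function on representations. For each dimension vector, this function is a power series in the matrix entries. Give each entry the degree of its arrow. The *order* of a function is the least degree that occurs for some dimension vector.

The ordinary trace embeds $P_{\rm cyc}$ in such functions, over any $R$. Indeed, every necklace of positive length is a power of a unique *primitive* necklace $w$, meaning one that is not a proper power. If $w$ has $n$ letters, arrange $n$ basis vectors in a circle. Let the $j$-th letter of $w$ act along the $j$-th edge by a variable $X_j$. Then $w^m$ has trace $(X_1\cdots X_n)^m$, and all other necklaces of positive length have trace zero.

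We will use two elementary properties.

**(T1)** If $x,y\in J^\natural$ and $x-y=z+\text{higher terms}$, with $z$ homogeneous, then both $\mathrm{Tr}_Fx-\mathrm{Tr}_Fy$ and $\mathrm{Tr}_Fx-_F\mathrm{Tr}_Fy$ equal $\mathrm{tr}\,z+\text{higher terms}$. This holds because $\mathrm{Tr}_FM-\mathrm{tr}\,M$ is at least quadratic in the entries of $M$.

**(T2)** If $\theta:F\to G$ is a homomorphism, then $\mathrm{Tr}_G\,\theta(x)=\theta(\mathrm{Tr}_Fx)$.

The next lemma is the basic integrality statement. Its proof adapts Amitsur's determinant formula [Am].

**Lemma 3.1.** *Let $\mathfrak a$ be the closed ideal generated by some of the arrows. Let $\Theta$ be an $F$-sum of terms $\mathrm{Tr}_Fx_j$ and their $F$-inverses, where $x_j\in\mathfrak a^\natural$ and $x_j\to0$. If $\Theta$ has order $\ge d$, then its part of degree $d$ is $\mathrm{tr}\,z$ for some $z\in\mathfrak a^\natural_d$.*

*Proof.* We show that
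$$\Theta={\sum_w}^F\,\mathrm{Tr}_F\,\gamma_w(w),\qquad \gamma_w\in TR[[T]],\tag{1}$$
where $w$ runs through representatives of the primitive necklaces in $\mathfrak a$. This suffices: the traces of the $w^m$ are independent, so the lowest terms in (1) cannot cancel.

Expressions of the form (1) are closed under convergent $F$-sums and $F$-inverses, since
$$\mathrm{Tr}_F\gamma(w)+_F\mathrm{Tr}_F\gamma'(w)=\mathrm{Tr}_F(\gamma+_F\gamma')(w).$$
So it is enough to treat $\Theta=\mathrm{Tr}_Fx$, where $x=\sum c_qq$ and $q$ runs through the closed paths in $\mathfrak a$. By (L), we may take $F$ universal and the $c_q$ indeterminates. Then $R$ is torsion-free, and $F$ has a logarithm $\ell(T)=\sum b_nT^n/n$.

Let $f_m(T)\in TR[[T]]$ be the $F$-sum of the $m$ roots of the polynomial $Y^m-T$. Then
$$\ell(f_m(T))=\sum_{j\ge1} b_{mj}T^j/j.$$
Expand $\mathrm{tr}\,\ell(x)$ in words whose letters are the paths $q$. Each word is a rotation of $u^j$ for a primitive word $u$, unique up to rotation. If $u$ has $m(u)$ letters, then $u^j$ has exactly $m(u)$ distinct rotations. Write $c_u$ and $q_u$ for the products of the coefficients and of the paths in $u$. We obtain
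$$\ell(\mathrm{Tr}_Fx)=\mathrm{tr}\,\ell(x)=\sum_u\sum_j\frac{b_{m(u)j}}{j}\,\mathrm{tr}\big((c_uq_u)^j\big)=\sum_u\ell\big(\mathrm{Tr}_Ff_{m(u)}(c_uq_u)\big).$$
Each nonzero $q_u$ is a rotation of a power of some $w$. This proves (1). ∎

**Corollary 3.2.** *Let $\Theta$ be as in Lemma 3.1. Suppose that $y_0\in\mathfrak a^\natural$ and that $\mathrm{Tr}_Fy_0-_F\Theta$ has order $\ge d$. Then there is $y\in\mathfrak a^\natural$, agreeing with $y_0$ in degrees $<d$, such that $\mathrm{Tr}_Fy=\Theta$.*

*Proof.* By Lemma 3.1, the degree $d$ part of the difference is $\mathrm{tr}\,z$ with $z\in\mathfrak a_d^\natural$. By (T1), replacing $y_0$ by $y_0-z$ makes the order exceed $d$. Repeat. ∎

Now return to the double of $Q$. An **$F$-relation** is a relation $r$ with $\mathrm{Tr}_Fr=0$.

**Lemma 3.3 (Theorem A(1)).** *$F$-relations exist, and any two differ by a strict automorphism of $P$.*

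*Proof.* Since $\mathrm{tr}\,\mu=0$, existence follows from Corollary 3.2 with $\mathfrak a=J$, $y_0=\mu$, $\Theta=0$ and $d=3$.

Suppose two $F$-relations first differ in degree $d$, by $z$. Then $\mathrm{tr}\,z=0$ by (T1), and Lemma 2.2 removes this difference by a strict automorphism. Automorphisms preserve the condition $\mathrm{Tr}_Fr=0$, so we can repeat and pass to the limit. ∎

**Examples.** For the additive law we may take $r=\mu$. For the multiplicative law, $\mathrm{Tr}_Fx=\det(1+x)-1$. Hence
$$\prod_{a\in Q_1}(1+aa^*)(1+a^*a)^{-1}-1$$
is a multiplicative relation. When $Q$ has one vertex, so is the surface group relation
$$\prod_{a\in Q_1}(1+a)(1+a^*)(1+a)^{-1}(1+a^*)^{-1}-1.$$

**Lemma 3.4.** *Suppose $G=F+cC_n+\text{terms of degree}>n$. Then, for every relation $r$,*
$$\mathrm{Tr}_Gr=\mathrm{Tr}_Fr-c\rho_n+\text{terms of degree}>2n.$$

*Proof.* The $G$-sum and the $F$-sum of variables $T_i$ differ by
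$$c\cdot\frac{(\sum T_i)^n-\sum T_i^n}{\nu(n)}$$
and higher terms. The $j$-th elementary symmetric function of the eigenvalues of $r$ has order $\ge2j$, and its part of degree $2j$ comes from $\mu$. Since $\mathrm{tr}\,\mu=0$, the fraction evaluates on $\mu$, over $\mathbb Z$, to $-\rho_n$. ∎

## 4. The deformation determines the formal group

In this section $Q$ is wild.

**Lemma 4.1.** *Let $d\ge3$ and let $y\in(\mu)^\natural$ be homogeneous of degree $d$.*

- *If $d=2n$ and $\mathrm{tr}\,y=c\rho_n$, then $y=b\mu^n+\kappa(\mu)$ for some $b\in R$ with $\nu(n)b=c$.*
- *If $d$ is odd and $\mathrm{tr}\,y=0$, then $y=\kappa(\mu)$.*

*In both cases $\kappa\in\mathfrak s_d^\natural$, and $\mathrm{tr}\,\kappa=0$ in $P'_{\rm cyc}$.*

*Proof.* First work over $\mathbb Z$. Put $I=(\mu)$ and $M=I_d/[I,P]_d$. We claim that $\mathrm{tr}:M\to(P_{\rm cyc})_d$ is injective.

Let $v\in I^m$ have degree $d$ and trace zero, with $m\ge1$. Modulo $[I,P]$, write $v=\sum x_1\mu\cdots x_m\mu$ as a sum of closed products. Put
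$$Y=\sum x_1\otimes\dots\otimes x_m\in(\Pi^{\otimes_Sm})^\natural.$$
Let $\mathrm{Nm}\,Y$ be the sum of the $m$ rotations of $Y$.

The cyclic derivative with respect to an arrow $a$ sends a closed path $q$ to $\sum_{q=q'aq''}q''q'$. Apply it to $\mathrm{tr}\,v=0$. Modulo $I^m$, only the derivatives of the displayed factors $\mu$ contribute. They give $\pm[a^*,\mathrm{Nm}\,Y]$ in $I^{m-1}/I^m=\Pi^{\otimes_Sm}$, where $(a^*)^*=a$. Thus $\mathrm{Nm}\,Y$ commutes with every arrow.

If $m=1$, it is central of degree $d-2>0$, so it vanishes by (P2). If $m\ge2$, its component of highest degree in the first tensor factor is killed on the left by every arrow, so it vanishes by (P1).

The rotations permute a $\mathbb Z$-basis of $(\Pi^{\otimes_Sm})^\natural$, so the norm is injective on coinvariants. Hence $Y$ vanishes in the coinvariants, and $v\in I^{m+1}+[I,P]$. Since $I^m$ vanishes in degree $d$ when $2m>d$, the claim follows by iteration.

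Now let $d=2n$. By (P3), $\overline M=M+\mathbb Z\rho_n$ is a direct summand of $(P_{\rm cyc})_d$, and
$$\overline M=(M\oplus\mathbb Z)/\mathbb Z(\mu^n,-\nu(n)).$$
Therefore $\overline M\otimes R$ embeds in $(P_{\rm cyc})_d\otimes R$. The hypothesis says that $(y,-c)$ has image zero. So $(y,-c)=b(\mu^n,-\nu(n))$ in $(M\otimes R)\oplus R$, for some $b\in R$.

Thus $y-b\mu^n$ is a sum of commutators $[x\mu x',x'']$. Replace the displayed $\mu$ by $s$ and take the $\natural$-part to obtain $\kappa$. For odd $d$, the module $M$ is itself a direct summand, and the same argument applies. ∎

**Proof of Theorem A(2).** If $\theta:F\to G$ is a strict isomorphism and $r$ is an $F$-relation, then $\theta(r)$ is a $G$-relation generating $(r)$. This gives one implication.

Conversely, by Lemma 2.1 we may suppose that an $F$-relation $r$ and a $G$-relation $r'$ generate the same ideal. For $d\ge3$ we construct a law $F_d$, strictly isomorphic to $F$, and an $F_d$-relation $r^{(d)}$ such that:

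- $(r^{(d)})=(r')$ and $r^{(d)}\equiv r'\pmod{J^d}$;
- $F_d$ and $G$ agree in all degrees $n$ with $2n<d$.

Start with $F_3=F$ and $r^{(3)}=r$. At stage $d$, let $y$ be the degree $d$ part of $r'-r^{(d)}$. It lies in $(\mu)$ by Lemma 2.4.

If $d=2n$, then $G=F_d+cC_n+\cdots$ by (L). Since $\mathrm{Tr}_Gr'=0=\mathrm{Tr}_{F_d}r^{(d)}$, Lemma 3.4 and (T1) give $\mathrm{tr}\,y=c\rho_n$. If $d$ is odd, they give $\mathrm{tr}\,y=0$. Take $b$ and $\kappa$ from Lemma 4.1. Put $\theta_d(T)=T+bT^n$ if $d=2n$, and $\theta_d(T)=T$ if $d$ is odd.

Apply Corollary 3.2 in $P'$, with $\mathfrak a=\mathfrak s$ and $y_0=s+\kappa$. It gives $\sigma\in\mathfrak s^\natural$ with
$$\sigma=s+\kappa+\text{terms of degree}>d,\qquad \mathrm{Tr}_{F_d}\sigma=\mathrm{Tr}_{F_d}s.$$
Define
$$F_{d+1}=\theta_d\big(F_d(\theta_d^{-1}T_1,\theta_d^{-1}T_2)\big),\qquad r^{(d+1)}=\theta_d\big(\sigma(r^{(d)})\big).$$
By (T2), $r^{(d+1)}$ is an $F_{d+1}$-relation. It generates $(r')$ and is congruent to $r^{(d)}+y$ modulo $J^{d+1}$. If $d=2n$, then $F_{d+1}=F_d+\nu(n)bC_n+\cdots$ agrees with $G$ through degree $n$. This completes the induction. The composites of the $\theta_d$ converge to a strict isomorphism $F\to G$.

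Finally, work over a field. For $\lambda\neq0$, put $F^\lambda=\lambda^{-1}F(\lambda T_1,\lambda T_2)$. If $r$ is an $F$-relation, then substituting $a^*\mapsto\lambda a^*$ in $\lambda^{-1}r$ gives an $F^\lambda$-relation. Hence isomorphic laws give isomorphic deformations.

Conversely, an isomorphism of deformations gives an automorphism $\varphi$ of $P$, permuting the vertices, with $\varphi((r))=(r')$. The quadratic part of $\varphi(r)$ is $\sum\lambda_ie_i\mu$, with all $\lambda_i\ne0$. It has trace zero, so the $\lambda_i$ all equal one scalar $\lambda$. Then $\lambda^{-1}\varphi(r)$ is an $F^\lambda$-relation generating $(r')$, and the strict case gives $F^\lambda\cong G$. ∎

## 5. Every Calabi–Yau deformation comes from a formal group

Call $Z_r$ **Calabi–Yau** if the trace $\omega_i\mapsto1$ extends to a cocycle on its Hochschild chain complex. This is a weak right Calabi–Yau structure. It exists, for example, if $Z_r$ is cyclic for the standard pairing. The condition is invariant under strict isomorphism and is preserved by base change.

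Here is its concrete form. Let $\Omega$ be the module of noncommutative 1-forms on $B_r$ over $S$, modulo commutators. It is spanned by the forms $b\,Dx$, where $x$ is an arrow or some $t_i$. The dual of the normalized Hochschild complex of $Z_r$ is the cone of
$$\Omega\to B_r^\natural,\qquad b\,Dx\mapsto[b,x].$$
This is also the complex obtained from the small bimodule resolution used in [LW]. Thus $Z_r$ is Calabi–Yau precisely when there is a form
$$\alpha=u\,Dt+\sum_a b_a\,Da,\qquad u\in1+J^\natural,\quad b_a\in B_r^{-1},$$
such that $\delta\alpha=0$ and the image of $\alpha$ in $B_r^\natural$ is a boundary. For $r=\mu$ we can take $\alpha=Dt$.

**Lemma 5.1.** *Suppose that $Z_r$ is Calabi–Yau and $r\equiv\mu+z\pmod{J^{d+1}}$, with $z$ of degree $d\geq3$. Then $d\cdot z=0$ in $\Lambda_d$.*

*Proof.* The equation $\delta\alpha=0$ gives $u\,Dr\in\sum_a(r)\,Da$. Apply the map $b\,Da\mapsto\mathrm{tr}(ba)$. If $\mathsf E$ is the derivation that multiplies each path by its length, we get
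$$\mathrm{tr}(u\,\mathsf Er)\in\mathrm{tr}((r)J).$$
Modulo terms of degree $>d$, we have $\mathsf Er=2r+(d-2)z$, $\mathrm{tr}\,r=\mathrm{tr}\,z$ and $(r)J=(\mu)J$. Also $\mathrm{tr}((u-1)r)\in\mathrm{tr}((r)J)$. Hence $d\,\mathrm{tr}\,z\in\mathrm{tr}((\mu)J)$. ∎

**Proof of Theorem A(3).**

*(a) implies (b).* Over $R\otimes\mathbb Q$, Lemmas 5.1 and 2.2 remove the terms of $r-\mu$ one degree at a time.

*(c) implies (a).* Let $r$ be an $F$-relation and $\ell$ the logarithm of $F$. The derivative $\ell'$ has coefficients in $R$. Put $\alpha=\ell'(r)\,Dt$; compare the additive and multiplicative forms in [BCS]. Since $\mathrm{tr}\,\ell(r)=\ell(\mathrm{Tr}_Fr)=0$ and $R$ is torsion-free, we have
$$\pm\delta\alpha=\ell'(r)\,Dr=D\,\mathrm{tr}\,\ell(r)=0.$$
The image $[\ell'(r),t]$ of $\alpha$ is a boundary, because $[r^n,t]=\delta\sum_{i+j=n-1}r^it^2r^j$.

*(b) implies (c).* We construct relations $r^{(d)}$, defining deformations strictly isomorphic to $Z_r$, and laws $F_d$, such that $\mathrm{Tr}_{F_d}r^{(d)}$ has order $\ge d$. Start with $r^{(3)}=r$ and the additive law.

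At stage $d$, Corollary 3.2 gives an $F_d$-relation $\bar r\equiv r^{(d)}\pmod{J^d}$. Let $z$ be the degree $d$ part of $r^{(d)}-\bar r$. By (T1), the degree $d$ part of $\mathrm{Tr}_{F_d}r^{(d)}$ is $\mathrm{tr}\,z$.

We claim that $z$ is torsion in $\Lambda_d$. Work over $R\otimes\mathbb Q$, and let $\ell$ be the logarithm of $F_d$. Then $\ell(\bar r)$ is an additive relation. By Lemma 3.3, $\varphi(\ell(\bar r))=\mu$ for a strict automorphism $\varphi$. Hence
$$\varphi(\ell(r^{(d)}))\equiv\mu+z\pmod{J^{d+1}}.$$
By (b), this relation defines a trivial deformation, which is Calabi–Yau. Lemma 5.1 proves the claim.

By (P3) and the flatness of $R$ over $\mathbb Z$, the class of $z$ in $\Lambda_d$ is $c\rho_n$ for some $c\in R$ if $d=2n$. It is zero if $d$ is odd. Use Lemma 2.2 to replace $r^{(d)}$ by a relation $r^{(d+1)}$ for which this equality holds already in $P_{\rm cyc}$.

If $d=2n$, choose $F_{d+1}=F_d+cC_n+\cdots$ by (L). If $d$ is odd, put $F_{d+1}=F_d$. By Lemma 3.4, $\mathrm{Tr}_{F_{d+1}}r^{(d+1)}$ has order $>d$. The laws, the relations and the isomorphisms all converge. In the limit we obtain a law $F$ and an $F$-relation. ∎

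**Remark.** The torsion-free hypothesis is necessary. Take a field of characteristic $p$, a one-vertex quiver, and $r=\mu+a^{p^j}$ with $p^j\ge3$. The form $Dt$ shows that $Z_r$ is Calabi–Yau. But $r$ is nonzero in the abelianization of $P$, whereas every $F$-relation vanishes there. The proof of Theorem B therefore uses the geometry of $X$ directly. It requires no lift to characteristic zero.

## 6. K3 and abelian surfaces

We prove Theorem B. The idea is that the determinant of the obstruction to deforming $E$ is trivial in the formal Brauer group. Written out, this says that the obstruction is an $F$-relation.

**Step 1: the formal Brauer group.** Cover $X$ by three affine open sets $U_0,U_1,U_2$, using a finite map to $\mathbb P^2$. Put $U=U_0\cap U_1\cap U_2$. By Artin–Mazur [AM], the functor
$$N\mapsto H^2(X,1+\mathcal O_X\otimes N)$$
on finite-dimensional commutative nilpotent $k$-algebras is a one-dimensional formal group. Our cover computes this cohomology, because the sheaf has a finite filtration with coherent quotients. We thus have natural homomorphisms
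$$\mathrm{cl}:1+\mathcal O(U)\otimes N\longrightarrow F(N),$$
which kill every element that extends to some $U_i\cap U_j$. Their tangent map gives an isomorphism $\eta:H^2(X,\mathcal O_X)\to k$.

By Serre duality, $\mathrm{Ext}^*(E,E)$ lies in degrees $0,1,2$. Its degree 2 part has a basis $\omega_i\in\mathrm{Ext}^2(E_i,E_i)$ with $\eta(\mathrm{tr}\,\omega_i)=1$.

**Step 2: the obstruction.** Represent the $E_i$ by bounded complexes of vector bundles. The ordered Čech complex $\mathcal C$ of $\mathcal End^\bullet(E)$ is a dg model of $\mathrm{RHom}(E,E)$. Choose a strictly $S$-unital minimal model and a quasi-isomorphism $(f_n)$ from it to $\mathcal C$.

Let $P$ be the completed tensor algebra over $S$ on the dual of $\mathrm{Ext}^1(E,E)$. As in §2, the minimal model is encoded by an element $r\in(J^2)^\natural$. We identify its quadratic term in Step 4. Put
$$x=\sum_a a^\vee\otimes a,\qquad \xi=\sum_n f_n(x,\dots,x)\in\mathcal C^1\hat\otimes J.$$
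We always work in $\bigoplus_{i,j}e_i\mathcal Ce_j\hat\otimes e_iPe_j$. The $A_\infty$-morphism equations give
$$K:=d\xi+\xi^2=\sum f_n\Big(x,\dots,x,\sum_i\omega_i\otimes e_ir,x,\dots,x\Big).\tag{2}$$
An overall sign depending on conventions can be absorbed into the coordinate on $F$.

Thus $K$ has coefficients in $I=(r)$. Let $I_+$ be the set of $\sigma(r)$ with $\sigma\in\mathfrak s$ of degree $\ge3$. Modulo terms with coefficients in $I_+$, we have $K\equiv\sum_i f_1(\omega_i)\otimes e_ir$.

The Čech components $\xi_i,\xi_{ij},\xi_{012}$ of $\xi$ have internal degrees $1,0,-1$. Put $\nabla_i=d_E+\xi_i$, $g_{ij}=1+\xi_{ij}$ and $H=\xi_{012}$. The components of $K$ are
$$K_i=\nabla_i^2,\qquad K_{ij}=\pm(\nabla_ig_{ij}-g_{ij}\nabla_j),\qquad K_{012}=g_{01}g_{12}-g_{02}+\nabla_0H+H\nabla_2.$$
On $U$, put $g=g_{01}g_{12}$ and $H'=Hg^{-1}$, and define the degree zero automorphism
$$c=(1+H'\nabla_0)(1+\nabla_0H')\,g\,g_{02}^{-1}.$$
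Expanding gives
$$c=1+\big(K_{012}+H'(\nabla_0g-g\nabla_2)+H'\nabla_0^2H\big)g_{02}^{-1}.$$
Here $H'$ has coefficients in $J$, while $\nabla_0g-g\nabla_2$ and $\nabla_0^2$ have coefficients in $I$. By (2), we can therefore write $c=C(r)$, where
$$C=1-\sum_qM_q\otimes q.$$
The sum runs over the paths $q$ in $\mathfrak s$, and the $M_q$ are degree zero endomorphisms of the graded bundle $E|_U$. Moreover, $-M_{s_i}$ is the $012$-component of $f_1(\omega_i)$. Its supertrace represents $\mathrm{tr}\,\omega_i\in H^2(X,\mathcal O_X)$.

**Step 3: the determinant of $c$.** Given an $N$-representation $V$, our operators act on $\bigoplus_iE_i\otimes V_i$. Let $\mathrm{sdet}$ be the alternating product of the determinants on the terms of this graded bundle.

The determinant of $1+H'\nabla_0$ in degree $n$ equals that of $1+\nabla_0H'$ in degree $n+1$. The first two factors of $c$ therefore cancel in $\mathrm{sdet}$, and
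$$\mathrm{sdet}\,c=\mathrm{sdet}(g_{01})\,\mathrm{sdet}(g_{12})\,\mathrm{sdet}(g_{02})^{-1}.$$
Each factor extends to a double intersection. Hence
$$\mathrm{cl}(\mathrm{sdet}\,c)=0.\tag{3}$$

**Step 4: the determinant of $C$.** Now let $V$ be an $N$-representation of $P'$. Amitsur's formula [Am] states that
$$\det\Big(1-\sum_q y_q\Big)=\prod_u\det(1-y_u),$$
where $u$ runs over the primitive words in the indices $q$ up to rotation, and $y_u$ is the corresponding product of matrices. Apply it with $y_q=M_q\otimes q$, so that $y_u=M_u\otimes q_u$. Words for which $q_u$ is not a closed path contribute 1. We get
$$\mathrm{sdet}\,C=\prod_u\det\chi_u(q_u),\qquad \chi_u(T)=\mathrm{sdet}(1-TM_u)\in1+T\mathcal O(U)[[T]].$$
Put $\gamma_u=\mathrm{cl}(\chi_u)\in Tk[[T]]$. Adjoining the eigenvalues of $q_u$ and using the naturality of $\mathrm{cl}$, we obtain
$$\mathrm{cl}(\mathrm{sdet}\,C)={\sum_u}^F\,\mathrm{Tr}_F\,\gamma_u(q_u).$$

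The only words of degree 2 are the $s_i$, and $\gamma_{s_i}=T+\cdots$ because $\eta(\mathrm{tr}\,\omega_i)=1$. Corollary 3.2 therefore gives $\sigma=s+\text{higher terms}\in\mathfrak s^\natural$ with
$$\mathrm{Tr}_F\sigma=\mathrm{cl}(\mathrm{sdet}\,C).$$
Substituting $s=r$ and using (3), we find $\mathrm{Tr}_F\,\sigma(r)=0$.

In degree 2, this says that the quadratic part of $r$ has trace zero. Equivalently, the Serre pairing on $\mathrm{Ext}^1(E,E)$ is alternating, also in characteristic 2. The pairing is nondegenerate, so we can choose a symplectic basis compatible with the $e_i$. Then the Ext-quiver is the double of a quiver $Q$, and the quadratic part of $r$ is $\mu$. Now $\sigma(r)$ is an $F$-relation generating $(r)$, so $\mathrm{RHom}(E,E)\simeq Z_F$.

**Step 5: consequences.** In characteristic zero, and for infinite height, $F$ is isomorphic to the additive law. As shown in §4, isomorphic laws give isomorphic deformations, and this direction does not use wildness. So $Z_F$ is formal. For wild $Q$, Theorem A(2) recovers $F$ from $Z_F$.

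If $F$ has finite height $h$, we may assume $F=T_1+T_2+cC_{p^h}+\cdots$ with $c\ne0$. By Lemma 3.4, Corollary 3.2 and (T1), there is an $F$-relation $\mu+z+\cdots$ with $\deg z=2p^h$ and $\mathrm{tr}\,z=c\rho_{p^h}$. For wild $Q$, the class $\rho_{p^h}$ generates a direct summand $\mathbb Z/p$ of $\Lambda_{2p^h}(\mathbb Z)$, by (P3). Hence $z\ne0$ in $\Lambda_{2p^h}(k)$, and Lemma 2.3 completes the proof. ∎

For example, let $X$ be ordinary and $k$ algebraically closed. Then $F$ is multiplicative, so $A_r$ is the completed multiplicative preprojective algebra. For a single simple sheaf with $\dim\mathrm{Ext}^1=2g>0$, it is the completed group algebra of the fundamental group of a genus $g$ surface. Theorem B may also be compared with Matsumoto's theorem [M] that the height of a K3 surface determines the coindices of its rational double points.

## 7. Dynkin type

Let $k$, $Q$ and $\Gamma$ be as in Theorem C. Let $\tilde Q$ be the extended Dynkin quiver, with extra vertex $0$ and extra arrow $a_0$. A tilde denotes the corresponding object for $\tilde Q$. We write MCM for maximal Cohen–Macaulay. The following known facts hold in every characteristic.

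**(D1)** For $d>0$, we have $\Lambda_d(k)\neq0$ exactly when $d\in\Delta(\Gamma,p)$ [S, Theorem 13.1.1].

**(D2)** There are exactly $1+|\Delta(\Gamma,p)|$ complete rational double points of type $\Gamma$ over $k$, by Artin's list [Ar, §3].

**(D3)** The ring $O=e_0\tilde\Pi e_0$ is a commutative normal graded domain $k[x,y,z]/(f)$, with $\deg x+\deg y+\deg z-\deg f=2$. The $O$-module $\tilde\Pi e_0$ is finitely generated and MCM, and $\tilde\Pi=\mathrm{End}_O(\tilde\Pi e_0)$. See [BGL], [GL, §8] and [Le].

**(D4)** A complete two-dimensional hypersurface singularity with finitely many indecomposable MCM modules is a rational double point [GK]. The quiver of its stable Auslander algebra is the double of its dual graph [AV, AR].

Here the *stable Auslander algebra* is the endomorphism algebra of the sum of all indecomposable MCM modules, modulo maps that factor through free modules.

**Lemma 7.1.** *Let $\Pi_\varepsilon$ be the path algebra of the double of $\tilde Q$ over $k[\varepsilon]/(\varepsilon^2)$, modulo $\tilde\mu-\varepsilon e_0$. The commutator in $e_0\Pi_\varepsilon e_0$ defines a bracket $\{\,,\}$ on $O$. This bracket generates the $O$-module of alternating biderivations of $O$.*

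*Proof.* Consider the dg algebra with $\delta t=\tilde\mu-\varepsilon e_0$. By (P1) and its long exact cohomology sequence, $\Pi_\varepsilon$ is flat over $k[\varepsilon]/(\varepsilon^2)$. So the bracket is well defined. It has degree $-2$.

The module of alternating biderivations is reflexive of rank one. It is freely generated by the Jacobian bracket of $f$, which vanishes nowhere on the smooth locus. By (D3), the Jacobian bracket also has degree $-2$. It remains to show that $\{\,,\}\ne0$. We use a trace argument, as in [CBH].

Suppose the bracket is zero, so that $O_\varepsilon=e_0\Pi_\varepsilon e_0$ is commutative. Let $K_\varepsilon$ be its localization at the prime $(\varepsilon)$. The modules $e_i\Pi_\varepsilon e_0\otimes_{O_\varepsilon}K_\varepsilon$ are finitely generated over $K_\varepsilon$ and flat over $k[\varepsilon]/(\varepsilon^2)$. Hence they are free over $K_\varepsilon$, and the one with $i=0$ has rank one. Taking the trace of $\tilde\mu=\varepsilon e_0$ on their direct sum gives $0=\varepsilon$, a contradiction. ∎

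**Lemma 7.2.** *For every relation $r$ on $Q$ there is $g\in e_0\tilde J^3e_0$ with the following property. For $\tilde r=r+[a_0,a_0^*]+g$, the ring $O'=e_0A_{\tilde r}e_0$ is commutative.*

*Proof.* For any $g$, Lemma 2.4 gives $\mathrm{gr}\,O'=O$. Suppose that commutators in $O'$ raise the total filtration degree by at least $n$. This holds for $n=1$. They then induce an alternating biderivation $\beta$ of $O$ of degree $n$. By Lemma 7.1, $\beta=h\{\,,\}$ for some $h\in O_{n+2}$. Lift $h$ to $e_0\tilde P_{n+2}e_0$. We show that replacing $g$ by $g+h$ replaces $n$ by $n+1$.

Let $u,v\in e_0\tilde Pe_0$ be homogeneous, with $\deg u+\deg v=L$. By Lemma 2.4,
$$[u,v]\equiv\sum_jx_j\tilde ry_j+b\pmod{\tilde J^{L+n+1}}.$$
Here $b$ is homogeneous of degree $L+n$ and represents $\beta(u,v)$. The elements $x_j\in e_0\tilde P$ and $y_j\in\tilde Pe_0$ are homogeneous, with $\deg x_j+\deg y_j\ge L-2$.

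Let $\sum'$ denote the sum over the terms where equality holds. Then $[u,v]=\sum'x_j\tilde\mu y_j$, so $\{u,v\}=\sum'x_je_0y_j$ in $O$. After replacing $\tilde r$ by $\tilde r+h$, the displayed congruence holds with $b-\sum'x_jhy_j$ in place of $b$. Since $O$ is commutative, this element represents $\beta(u,v)-h\{u,v\}=0$.

The successive corrections converge, and in the limit all commutators vanish. ∎

**Proposition 7.3.** *For every relation $r$ on $Q$, the algebra $A_r$ is the stable Auslander algebra of a rational double point of type $\Gamma$.*

*Proof.* Take $\tilde r$ and $O'$ from Lemma 7.2. Put $\tilde A=A_{\tilde r}$ and $M=\tilde Ae_0$. Since $\mathrm{gr}\,O'=O$, we have
$$O'\cong k[[x,y,z]]/(f+\text{terms of higher weight}).$$
Since $\mathrm{gr}\,M=\tilde\Pi e_0$, the $O'$-module $M$ is finitely generated and MCM. By (D3), the composite
$$\mathrm{gr}\,\tilde A\to\mathrm{gr}\,\mathrm{End}_{O'}(M)\hookrightarrow\mathrm{End}_O(\mathrm{gr}\,M)$$
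is an isomorphism. By completeness, $\tilde A=\mathrm{End}_{O'}(M)$. Also $\mathrm{gl.dim}\,\tilde A\le\mathrm{gl.dim}\,\tilde\Pi=2$.

We now apply Auslander's standard argument. As $O'$ is Gorenstein, any MCM module $M'$ is the kernel of a map of finitely generated free modules. Since $O'=e_0M$ is a summand of $M$, the module $\mathrm{Hom}(M,M')$ is the kernel of a map of projective $\tilde A$-modules. It is therefore projective. The functor $\mathrm{Hom}(M,-)$ is fully faithful, so $M'\in\mathrm{add}\,M$.

Thus the $e_iM$ are exactly the indecomposable MCM modules. By (D4), $O'$ is a rational double point. Its stable Auslander algebra is $\tilde A/\tilde Ae_0\tilde A=A_r$, whose quiver is the double of $\Gamma$. By (D4) again, its type is $\Gamma$. ∎

**Proof of Theorem C.** By (D1), for each $d\in\Delta(\Gamma,p)$ we can choose $z_d\in P_d^\natural$ that is nonzero in $\Lambda_d$. By Lemma 2.3, the algebras $A_\mu$ and $A_{\mu+z_d}$ are pairwise non-isomorphic. So there are at least $1+|\Delta(\Gamma,p)|$ isomorphism classes of algebras $A_r$.

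By Proposition 7.3, each class is the stable Auslander algebra of a rational double point of type $\Gamma$. By (D2), there are exactly $1+|\Delta(\Gamma,p)|$ such singularities. Hence our list is complete, and taking the stable Auslander algebra is a bijection from the singularities to the list. Lemma 2.1 translates this into the statement about deformations. ∎
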